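\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{times}
\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\cH{{\mathcal H}}
\def\cP{{\mathcal P}}
\def\del{\partial}
\def\dbar{\bar\partial}
\def\eps{\varepsilon}
\def\hook{\mathbin{\lrcorner}}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\im}{Im}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Stein complements in arbitrary\\ closed symplectic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Building on Donaldson's construction of symplectic hypersurfaces \cite{Do},
E.~Giroux obtained the following result \cite[Theorem 2]{Gi}:

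\begin{theorem}[Giroux] \label{t:gi}
Suppose that the symplectic form $\omega$ of a closed manifold $V$ has integral
periods. As soon as the integer $k$ is large enough, $k[\omega]$ is Poincaré dual
to a symplectic hypersurface $W$ whose complement carries a complex structure $J$
and an exhausting $J$-convex function $\phi$, without critical points near $W$,
such that $\omega = dd^J\phi$ on $V-W$.
\end{theorem}

Here a \emph{hypersurface} is a closed submanifold of real codimension $2$,
$d^J\phi := -d\phi\circ J$, and $\phi$ is \emph{$J$-convex} if
$dd^J\phi(\xi,J\xi)>0$ for all $\xi\ne0$. We call $\phi$ \emph{exhausting} if the
sets $\{\phi\le c\}$, $c<\sup\phi$, are compact.%
\footnote{This is the sense in which the potential constructed in \cite{Gi} is
exhausting: it extends to a compactification of $V-W$ and is maximal along the
boundary.}
A complex manifold with such a function is Stein \cite{Gr}. A \emph{domain} is a
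compact manifold with boundary, and a \emph{Stein domain} is a compact regular
sublevel set of a $J$-convex function on a complex manifold.

The model for Theorem \ref{t:gi} is the complement of a hyperplane section in a
projective manifold, and two features of this model are lost in the statement.
First, integrality plays no role in the model: any Kähler form on a projective
manifold restricts to a Kähler form on the Stein complement. Second, the complex
structure of the complement is the one we started from. In Theorem \ref{t:gi} it
comes from the existence theorem of Cieliebak and Eliashberg \cite{CE}, which does
not keep it near the almost complex structure used to construct $W$. Our main
result recovers both features. We fix any norm on $H^2(V;\R)$.

\begin{theorem}[Kähler Stein Complements] \label{t:main}
Let $(V,\omega)$ be any closed symplectic manifold, $J_0$ a compatible almost
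complex structure and $\eps$ a positive number. There is a constant $C$ such that,
for every sufficiently large real number $k$ and every class $A\in H^2(V;\Z)$ with
$\|A-k[\omega]\|\le\sqrt k$, one can find:
\begin{itemize}
\item
a symplectic hypersurface $W$ Poincaré dual to $A$;
\item
a complex structure $J$ on $V-W$ for which $\omega$ is a Kähler form and $V-W$ is
the interior of a Stein domain;
\item
a neighborhood of $W$, of volume at most $\eps$, outside which
\begin{equation} \label{e:close}
   |J-J_0|\le Ck^{-1/2} \quad\text{and}\quad |\nabla J|\le C
\end{equation}
for the metric $g:=\omega(\cdot,J_0\cdot)$.
\end{itemize}
\end{theorem}

Classes $A$ as above exist for all large $k$, since the integral classes form a
lattice. So \emph{every closed symplectic manifold is Kähler and Stein away from a
smooth symplectic hypersurface}. This is not a formal consequence of Theorem
\ref{t:gi} applied to a nearby rational form, because the size of the admissible
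perturbations of that form would depend on the complex structure attached to it.
The last item is new for integral forms as well. It cannot be improved to a
$C^1$-approximation at any point where the Nijenhuis tensor of $J_0$ is non-zero.

In general $\omega$ is not exact on $V-W$, and to get a global potential we must
let $W$ have several branches. A \emph{normal crossing divisor with $N$
components} is a union of connected hypersurfaces $W_1,\dots,W_N$ all of whose
multiple intersections (including the $W_j$ themselves) are transverse and
symplectic, with intersection orientation equal to the symplectic orientation. The
number of components needed turns out to be the rank of the \emph{period group}
$\langle[\omega],H_2(V;\Z)\rangle\subset\R$.

\begin{theorem}[Global Potentials] \label{t:pot}
Let $(V,\omega)$ be a closed connected symplectic manifold of dimension at least
$4$ whose period group has rank $N$. For every sufficiently large real number $k$,
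one can find:
\begin{itemize}
\item
a normal crossing divisor $W$ with $N$ components, which are dual to classes at
bounded distance from $k[\omega]$ (if $k[\omega]$ is integral, then $N=1$ and $W$
is dual to $k[\omega]$);
\item
a complex structure $J$ on $V-W$ and an exhausting $J$-convex Morse function
$\phi$, with finitely many critical points, such that $\omega=dd^J\phi$ on $V-W$.
\end{itemize}
Given $J_0$ and $\eps$, the last item of Theorem \ref{t:main} can be achieved too.
On the other hand, $\omega$ is not exact on the complement of any normal crossing
divisor with fewer than $N$ components.
\end{theorem}

Theorem \ref{t:pot} contains Theorem \ref{t:gi}. Since the gradient of $\phi$ is a
Liouville field, it also shows that $V-W$ is exhausted by Weinstein domains.

The closest earlier work on irrational forms is due to Opshtein \cite{Op}. He
proved that $[\omega]$ is always a positive combination of classes dual to
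symplectic hypersurfaces which meet transversely and positively, and he pointed out
the role of the number $N$. In dimension $4$ he also described a Liouville form on
the complement; see \cite{Be} for a recent application, and \cite{Mc} for Liouville
structures on divisor complements in higher dimensions. What Theorem \ref{t:pot}
adds to this is the Stein structure.

Our proofs use neither \cite{CE} nor the transversality of derivatives established
in \cite{Gi}. At the scale $k^{-1/2}$, the structure $J_0$ is nearly integrable.
Outside a thin tube around $W$, Donaldson's section provides a $J_0$-convex
function whose oscillation is bounded independently of $k$. We sweep out its
sublevel sets in a bounded number of steps, and at each step we extend a Kähler
structure over a family of disjoint balls (Section \ref{s:kahler}). It then remains
to absorb the tube without changing the symplectic form (Sections \ref{s:stein} and
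\ref{s:pot}).

\begin{remark}[What Is Not Claimed]
The lower bound on $k$ depends on $(V,\omega,J_0,\eps)$ and is not made explicit.
Moreover, in the projective model the potential tends to $+\infty$ along $W$. We do
not obtain this property in Theorem \ref{t:pot}.
\end{remark}

\section{Symplectic hypersurfaces and approximate potentials} \label{s:don}

It is enough to consider an arbitrary sequence of values of $k$ tending to
infinity, each given with its class $A$, and to find a constant $C$ which works for
all but finitely many terms. Indeed, if Theorem \ref{t:main} were false, there
would be such a sequence whose $m$-th term has no solution with $C=m$. The same
remark applies to Theorem \ref{t:pot}. From now on, objects depend on $k$,
\emph{constants} do not, and all assertions are made for large $k$. Our conventions
are as follows:
\begin{itemize}
\item
$\dim V=2n$, and norms and distances refer to the metric $g_k:=kg$;
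\item
a tensor field or section on a subset of $V$ is \emph{bounded} if, for each
$m\ge0$, its $m$-th covariant derivative is uniformly $O(1)$, and it is
\emph{negligible} if each of these derivatives is uniformly $O(k^{-1/2})$;
\item
a $2$-form $\Omega$ is \emph{uniformly positive} if
$\Omega(\xi,J_0\xi)/|\xi|^2$ is bounded below by a positive constant;
\item
$x\asymp y$ means that $x/y$ lies between two positive constants.
\end{itemize}
On a ball of constant radius, we use the normal coordinates $z=(z_1,\dots,z_n)$
given by a unitary frame at the center. In these coordinates, $g_k$ and $J_0$
differ negligibly from the Euclidean metric and the standard complex structure $I$.
In particular, if $f$ is a bounded function, the $(0,2)$-part of $dd^{J_0}f$ is
negligible.

Fix a vector space $\cH$ of closed $2$-forms which contains $\omega$ and maps
isomorphically onto $H^2(V;\R)$. Let $A_1,\dots,A_N$ be integral classes within
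distance $\sqrt k$ of $k[\omega]$, where $N$ is for now any constant, and let
$\omega_j\in\cH$ represent $A_j$. The forms $\omega_j-k\omega$ are negligible. Let
$L_j$ be a Hermitian line bundle with Chern class $A_j$, equipped with a unitary
connection of curvature $-2\pi i\omega_j$. We write $\nabla''$ for the
$J_0$-antilinear part of the connection. A section $s$ is \emph{$\eta$-transverse}
if, wherever $|s|\le\eta$, its derivative $\nabla s$ has a right inverse of norm at
most $1/\eta$.

\begin{proposition}[Donaldson, Auroux] \label{p:sec}
There are a constant $\eta>0$ and bounded sections $s_j$ of $L_j$, with
$\nabla''s_j$ negligible, such that $(s_j)_{j\in S}$ is $\eta$-transverse for every
non-empty set $S\subset\{1,\dots,N\}$.
\end{proposition}

\begin{proof}
For the metric $g$, the curvature $F$ of $L_j$ satisfies
$iF(\xi,J_0\xi)\ge k\,g(\xi,\xi)$, $|F^{0,2}|_g=O(\sqrt k)$ and
$|\nabla^mF|_g=O(k)$. Hence the bundles $\bigoplus_{j\in S}L_j$ are asymptotically
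very ample and locally splittable in the sense of \cite[Section 2]{Au}. For such
bundles, \cite[Theorem 1.1]{Au}, applied to $0$-jets and to the zero section, says
the following. Given a constant $\delta>0$, any bounded section with negligible
$\nabla''$ is within $C^1$-distance $\delta$ of another such section which is
$\eta$-transverse for some constant $\eta>0$. Start from the zero sections and
apply this to each $S$ in turn, with $\delta$ so small that at least half of the
transversality already obtained survives.
\end{proof}

The zero set $W_j$ of $s_j$ is a hypersurface dual to $A_j$. All multiple
intersections of the $W_j$ are transverse, and their oriented tangent spaces are
$O(k^{-1/2})$-close to complex subspaces. They are therefore symplectic, with the
right orientation. Set
$$ W:=W_1\cup\dots\cup W_N, \qquad r:=\min_j|s_j|. $$
Take weights $a_j$, bounded below by a positive constant, with
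$\sum a_j=1+O(k^{-1/2})$. Define a function $\phi$ and a real $1$-form $\lambda$ on
$V-W$ by
$$ \phi:=-\frac1{2\pi}\sum_j a_j\log|s_j|, \qquad
   d\phi+i\lambda=-\frac1{2\pi}\sum_j a_j\frac{\nabla s_j}{s_j}. $$
Then $\phi\to+\infty$ if and only if $r\to0$, uniformly in $k$. The form
$d\lambda=\sum a_j\omega_j$ differs negligibly from $k\omega$. We denote by $Z$ the
Liouville field of $\lambda$, defined by $Z\hook d\lambda=\lambda$.

\begin{lemma}[Approximate Potentials] \label{l:pot}
\leavevmode
\begin{itemize}
\item[(a)]
For every constant $\tau>0$, on the set $\{r>\tau\}$, the function $\phi$ is
bounded and the forms $\lambda-d^{J_0}\phi$ and $k\omega-dd^{J_0}\phi$ are
negligible.
\item[(b)]
There is a constant $\tau_0>0$ such that $|d\phi|\asymp r^{-1}$ and
$Z\cdot\phi\asymp r^{-2}$ on $\{0<r\le\tau_0\}$. This remains true if a negligible
form is added to $\lambda$.
\item[(c)]
The volume of $\{r<\tau\}$ in $(V,\omega)$ is at most a constant times $\tau^2$.
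\end{itemize}
\end{lemma}

\begin{proof}
Part (a) follows from the identity
$$ \lambda-d^{J_0}\phi=-\frac1\pi\sum_j a_j\im\frac{\nabla''s_j}{s_j}. $$

For (b), the bound $|d\phi|=O(r^{-1})$ is clear. At a point where $r\le\eta/N$, let
$S$ be the set of indices $j$ with $|s_j|\le\eta/N$. Transversality gives a vector
$\xi$ with $|\xi|\le\sqrt N/\eta$ and $\nabla_\xi s_j=-s_j/|s_j|$ for all $j\in S$.
Then
$$ 2\pi\,d\phi(\xi)\ge\sum_{j\in S}\frac{a_j}{|s_j|}-O(1), $$
so $|d\phi|\asymp r^{-1}$ when $r$ is small. The identity above gives
$|\lambda-d^{J_0}\phi|=O(k^{-1/2}r^{-1})$, also after a negligible change of
$\lambda$. Since $\nabla\phi\hook k\omega=d^{J_0}\phi$, we get
$|Z-\nabla\phi|=O(k^{-1/2}r^{-1})$, and (b) follows.

For (c), we may assume that $\tau\le\eta/2$. Cover $V$, with bounded multiplicity,
by balls of small constant radius. On a ball which meets $\{|s_j|<\tau\}$, the
section $s_j$, read in a radial unitary trivialization, gives two of the
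coordinates of a uniformly bi-Lipschitz chart. So $\{|s_j|<\tau\}$ fills a
proportion $O(\tau^2)$ of this ball.
\end{proof}

\section{Almost complex structures and Kähler structures} \label{s:kahler}

The next proposition is the core of the paper. Note that it makes no assumption on
the cohomology class of $\Omega$.

\begin{proposition}[Kähler Approximation] \label{p:app}
Let $c_0<c_1$ be constants, $U\subset V$ an open set, and
$\psi\colon U\to(-\infty,c_1)$ a function whose sublevel sets $\{\psi\le c\}$,
$c<c_1$, are compact. Let $\Omega$ be a closed $2$-form on $U$. Assume that:
\begin{itemize}
\item
$\psi$ is bounded and $dd^{J_0}\psi$ is uniformly positive;
\item
$\Omega$ is bounded and uniformly positive, and its $(0,2)$-part is negligible.
\end{itemize}
Then $\{\psi<c_0\}$ carries an integrable complex structure $J$ such that $\Omega$
is a Kähler form and $J-J_0$ is negligible.
\end{proposition}

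A complex structure with these two properties, on any open subset of $U$, will be
called \emph{good}. The proof combines Grauert's bump method \cite{Gr} with the
coloring of balls used in \cite{Do}. The local step is the following lemma. Its
construction of holomorphic coordinates comes from Hörmander's proof of the
Newlander--Nirenberg theorem \cite[Section 5.7]{Ho}; compare also Hamilton's
stability theorem \cite{Ha}.

\begin{lemma}[Local Extension] \label{l:ext}
Let $\rho,\sigma>0$ and $c$ be constants, and let $B_m$ denote the open ball of
radius $m\rho$ about a point $p$. Suppose that $\psi$ and the closed form $\Omega$
satisfy the two itemized assumptions above on $B_8$. If $J$ is a good structure on
$B_5\cap\{\psi<c\}$, there is a good structure on $B_3$ which coincides with $J$ on
$B_3\cap\{\psi<c-\sigma\}$. The estimates are uniform in $p$.
\end{lemma}

\begin{proof}
Set $Q:=B_5\cap\{\psi<c\}$ and $Q':=B_4\cap\{\psi<c-\sigma\}$. Let $\chi$ be a
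fixed cutoff function of $\psi$, equal to $1$ where $\psi\le c-\sigma$ and to $0$
where $\psi\ge c-\sigma/2$.

\smallskip\noindent
\emph{1) The $\dbar$-equation.}
We claim that every negligible $\dbar_J$-closed $(0,1)$-form $\theta$ on $(Q,J)$
can be written $\theta=\dbar_Jf$, where $\chi f$, extended by zero, is negligible
on $B_4$.

Since $J-J_0$ and $J-I$ are negligible, $\psi$ and $|z|^2$ are uniformly $J$-convex
on $Q$. So the function $-\log(c-\psi)-\log(25\rho^2-|z|^2)$ is $J$-convex, proper
and bounded below, and $(Q,J)$ is Stein. We use Hörmander's estimate in the
following form \cite[Chapter VIII, Section 6]{De}: on a Stein manifold with a
Kähler form $\Omega$, not necessarily complete, and a function $\Psi$ such that
$i\del\dbar\Psi+\Ric(\Omega)\ge\Omega$, every $\dbar$-closed $(0,1)$-form $\theta$
in $L^2(e^{-\Psi})$ is equal to $\dbar f$ for some $f$ with
$$ \int|f|^2e^{-\Psi}\,\Omega^n\le C_n\int|\theta|^2e^{-\Psi}\,\Omega^n. $$
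The Kähler metric of $Q$ is bounded and uniformly equivalent to $g_k$, so its Ricci
curvature is $O(1)$ and we can take for $\Psi$ a constant multiple of $|z|^2$. This
gives $\|f\|_{L^2(Q)}=O(k^{-1/2})$. Each point of $B_4\cap\{\psi\le c-\sigma/2\}$
is the center of a ball of constant radius contained in $Q$. Interior elliptic
estimates on these balls prove the claim.

\smallskip\noindent
\emph{2) Extension of the complex structure.}
The forms $\dbar_Jz_l$ are negligible. Write $\dbar_Jz_l=\dbar_Jf_l$ as in Step 1.
The map $(z_l-\chi f_l)_l\colon B_4\to\C^n$ differs negligibly from $z$, so it is a
local diffeomorphism, and it is $J$-holomorphic on $Q'$. The pullback $J_1$ of $I$
by this map is integrable, differs negligibly from $J_0$, and equals $J$ on $Q'$.

\smallskip\noindent
\emph{3) Extension of the Kähler form.}
The $(0,2)$-part of $\Omega$ with respect to $I$ is $\dbar_I$-closed and negligible
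on $B_8$. By the Dolbeault lemma with interior estimates, it equals
$\dbar_I\gamma_0^{0,1}$ on $B_7$ for a negligible real $1$-form $\gamma_0$. The
bounded closed form $\Omega-d\gamma_0$ has type $(1,1)$ for $I$, so it has a
bounded potential $\varphi$ on $B_5$:
$$ \Omega=d\,(d^I\varphi+\gamma_0). $$
On $Q$, the form $\gamma:=d^I\varphi+\gamma_0-d^J\varphi$ is negligible, and
$d\gamma=\Omega-dd^J\varphi$ has type $(1,1)$ for $J$. Hence the $(0,1)$-part of
$\gamma$ is $\dbar_J$-closed. Step 1 writes it as $\dbar_J(u_1+iu_2)$ with
$u_1,u_2$ real, which means that $\gamma=du_1+d^Ju_2$. Now define on $B_4$
$$ \gamma_1:=d^{J_1}(\varphi+\chi u_2)+d(\chi u_1)-d^I\varphi-\gamma_0. $$
This form is negligible and vanishes on $Q'$. Moreover,
$\Omega+d\gamma_1=dd^{J_1}(\varphi+\chi u_2)$ is a Kähler form for $J_1$.

\smallskip\noindent
\emph{4) Return to $\Omega$.}
The Moser vector fields $\xi_t$ defined by
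$\xi_t\hook(\Omega+t\,d\gamma_1)=-\gamma_1$ are negligible and vanish on $Q'$.
Their flow at time $1$ is an embedding $h\colon B_3\to B_4$ which differs
negligibly from the inclusion, is the identity on $B_3\cap Q'$, and satisfies
$h^*(\Omega+d\gamma_1)=\Omega$. The structure $h^*J_1$ is the one we want.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:app}]
Since $d\psi$ is bounded, there is a constant $\rho>0$ such that all balls of
radius $8\rho$ centered in $\{\psi\le c_0\}$ lie in $U$. Choose a maximal
$\rho$-separated subset of $\{\psi\le c_0\}$. Each of its points has $O(1)$ others
within distance $16\rho$. So we can color the points with a constant number $D$ of
colors in such a way that balls of radius $8\rho$ about points of the same color
are disjoint. To each point attach a standard bump function, equal to $1$ on the
ball of radius $\rho$ and supported in the ball of radius $2\rho$. Let $\chi_j$ be
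the sum of the bumps of color $j$, and set
$$ \psi_j:=\psi-\delta\,(\chi_1+\dots+\chi_j), \qquad 0\le j\le D. $$
We take the constant $\delta>0$ so small that all forms $dd^{J_0}\psi_j$ are
uniformly positive. Note that $\psi_0=\psi$, and that $\psi_D\le\psi-\delta$ on
$\{\psi\le c_0\}$.

For a constant $c$, let $\cP(j,c)$ be the assertion that $\{\psi_j<c\}$ carries a
good structure. Then
$$ \cP(j-1,c)\ \Longrightarrow\ \cP(j,c-\sigma)
   \qquad\text{for every constant $\sigma>0$.} $$
To see this, apply Lemma \ref{l:ext} to $\psi_{j-1}$ at all points of color $j$. We
obtain a good structure on the union of $\{\psi_{j-1}<c-\sigma\}$ and the disjoint
balls $B_3$. This union contains $\{\psi_j<c-\sigma\}$, because $\psi_j=\psi_{j-1}$
outside these balls.

Taking $\sigma=\delta/(2D)$ and running through all colors, we get
$$ \cP(0,c)\ \Longrightarrow\ \cP(D,c-\delta/2)\ \Longrightarrow\
   \cP\bigl(0,\min(c+\delta/2,\,c_0)\bigr). $$
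Since $\psi$ is bounded, there is a constant $c$ for which $\{\psi<c\}$ is empty,
so that $\cP(0,c)$ holds. From there we reach $\cP(0,c_0)$ in a number of steps
which does not depend on $k$.
\end{proof}

\section{Symplectic hypersurfaces and Stein domains} \label{s:stein}

In this section $N=1$, $A_1=A$ and $a_1=1$, so that $r=|s_1|$ and
$\phi=-\frac1{2\pi}\log r$. Proposition \ref{p:app} does not apply to the whole of
$V-W$, where $\phi$ is unbounded. We therefore compress $V-W$ into a sublevel set.

\begin{proposition}[Compact Models] \label{p:model}
Let $r_0>0$ be a sufficiently small constant and write
$G:=\{r\ge r_0/4\}=\{\phi\le c\}$. There are a constant $\mu>0$ and a closed
$2$-form $\Omega$ on $\{\phi<c+\mu\}$ such that:
\begin{itemize}
\item
$\Omega$ is bounded and uniformly positive, and its $(0,2)$-part is negligible;
\item
there is a symplectomorphism $(\Int G,\Omega)\to(V-W,k\omega)$ which is the
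identity on $\{r\ge r_0\}$.
\end{itemize}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{t:main}]
By Lemma \ref{l:pot}, we can take $r_0$ so small that $\{r\le r_0\}$ has volume at
most $\eps$ and $c$ is a regular value of $\phi$. Proposition \ref{p:app}, applied
to $\phi$ and $\Omega$, gives a complex structure $J$ on $\{\phi<c+\mu/2\}$ for
which $\Omega$ is Kähler. Since $J-J_0$ is negligible, $\phi$ is $J$-convex, and so
$(G,J)$ is a Stein domain. Carry $J$ to $V-W$ by the symplectomorphism. It is
unchanged on $\{r>r_0\}$, where $J-J_0$ and its first derivative are therefore
$O(k^{-1/2})$ for $g_k$. In terms of $g$, this gives \eqref{e:close}.
\end{proof}

The proof of Proposition \ref{p:model} rests on three lemmas. The first one is a
variant of the rescaling lemma at the end of \cite{Gi}, and the function $q$ below
is borrowed from there.

\begin{lemma}[Bending] \label{l:bend}
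Let $J$ be an almost complex structure on a domain $G$, let $\psi\le c$ be a
$J$-convex function with regular level set $\del G=\{\psi=c\}$, and let $a$ be a
positive function defined near $\del G$. There is a function $b\ge0$, supported in
any prescribed collar of $\del G$, such that:
\begin{itemize}
\item
$\psi+b$ is $J$-convex and has the same critical points as $\psi$;
\item
$b$ is constant on $\del G$, and $db=a\,d\psi$ along $\del G$.
\end{itemize}
Suppose in addition that $J=J_0$ and $\psi=\phi$, with $G$ as in Proposition
\ref{p:model}, and that $a$ is bounded and $a\asymp1$ on a neighborhood of $\del G$
of constant size. Then, for some constant $\mu>0$, the function $b$ can be taken
defined and bounded on $\{\phi<c+\mu\}$, with $dd^{J_0}(\phi+b)$ uniformly
positive.
\end{lemma}

\begin{proof}
Put $t:=\psi-c$ and $q:=(a+Mt)\,t$. Along $\del G$,
$$ dd^J(\psi+q)=(1+a)\,dd^J\psi+da\wedge d^J\psi+d\psi\wedge d^Ja
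   +2M\,d\psi\wedge d^J\psi. $$
On a pair $(\xi,J\xi)$, the last term equals $2M\ell^2$, where
$\ell^2:=d\psi(\xi)^2+d\psi(J\xi)^2$, and the two middle terms are
$O(\ell\,|\xi|)$. So the sum is positive for large $M$. Fix such an $M$, and a
positive lower bound $a_0$ for $a$ near $\del G$. For small $\mu$, on the set
$\{|t|\le\mu\}$, the function $\psi+q$ is $J$-convex, $a+Mt\ge a_0/2$, and $q$
increases along the gradient of $\psi$.

Let $\delta:=a_0\mu/8$. Choose a smooth convex function $m$ with $m(x)=0$ for
$x\le-\delta/2$ and $m(x)=x$ for $x\ge\delta/2$, and set $b:=m(q+\delta)$. This
function vanishes for $-\mu\le t\le-\mu/2$, so we can extend it by zero to
$\{t\le-\mu\}$. It equals $q+\delta$ near $\del G$. Since $0\le m'\le1$ and
$m''\ge0$, we have
$$ dd^J(\psi+b)\ge(1-m')\,dd^J\psi+m'\,dd^J(\psi+q) $$
on all pairs $(\xi,J\xi)$. The stated properties follow. Under the additional
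assumptions, $M$, $a_0$, $\mu$ and $m$ can be chosen independently of $k$.
\end{proof}

The second lemma shows that inflating a symplectic form near the boundary amounts
to attaching a collar. It is a version of Moser's argument.

\begin{lemma}[Absorption of Collars] \label{l:collar}
Let $(G',\Omega)$ be a symplectic domain. Suppose that a collar of $\del G'$ is
identified with a region $\{(y,v): w^-(y)<v\le w'(y)\}$ of $K\times\R$, in which
$$ \Omega=\beta+d(v\alpha) $$
for some forms $\alpha,\beta$ on the closed manifold $K$. Let $w$ be a function on
$K$ with $w^-<w<w'$, and let $G:=G'-\{v>w\}$. Let $\zeta$ be a $1$-form on $G$
which induces $(w'-w)\,\alpha$ on $\del G\cong K$, and assume that
$\Omega+t\,d\zeta$ is symplectic for all $t\in[0,1]$. Then there is a
symplectomorphism
$$ (G,\Omega+d\zeta)\longrightarrow(G',\Omega) $$
which induces the identity of $K$ between the boundaries. It can be taken equal to
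the identity near any given compact subset of $\Int G$ disjoint from the support of
$\zeta$.
\end{lemma}

\begin{proof}
Let $\kappa$ be a function on $G$ which is supported in a thin collar, is
non-decreasing in $v$ and equals $1$ on $\del G$. The formula
$f_t(y,v):=(y,\,v+t\kappa\,(w'-w))$ defines embeddings $f_t\colon G\to G'$, and
$f_1$ is a diffeomorphism. We have $f_t^*\Omega=\Omega+t\,d\zeta'$, where
$\zeta':=\kappa\,(w'-w)\,\alpha$. So it suffices to compare the forms
$\Omega+d\zeta'$ and $\Omega+d\zeta$ on $G$.

Consider the two paths of $1$-forms
$$ t\zeta' \qquad\text{and}\qquad t\zeta+t\,\theta(t)\,(\zeta'-\zeta),
   \qquad t\in[0,1], $$
where the cutoff function $\theta$ equals $1$ near $0$ and has very small support.
They agree for small $t$, and they induce the same path on $\del G$. Let $\zeta_t$
be either of them. The forms $\Omega_t:=\Omega+d\zeta_t$ are symplectic. The closed
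form
$$ \widehat\Omega:=\Omega_t+dt\wedge\dot\zeta_t \qquad\text{on } G\times[0,1] $$
has its kernel spanned by $\del_t+\xi_t$, where $\xi_t\hook\Omega_t=-\dot\zeta_t$.
With $w_t:=w+t(w'-w)$, the form induced on $\del G$ by $\xi_t\hook\Omega_t^n$ is
$$ -n\,(w'-w)\,\alpha\wedge(\beta+w_t\,d\alpha)^{n-1}. $$
It is negative, because $\Omega^n=n\,dv\wedge\alpha\wedge(\beta+v\,d\alpha)^{n-1}$.
So $\xi_t$ points inwards along $\del G$.

Thus each orbit of $\del_t+\xi_t$ enters $G\times[0,1]$ transversely through
$$ \Sigma:=(G\times\{0\})\cup(\del G\times[0,1]) $$
and leaves through $G\times\{1\}$. Round the corner of $\Sigma$, keeping it
transverse to the orbits, inside the region where the two paths agree. Following
the orbits then gives a symplectomorphism from $(\Sigma,\widehat\Omega)$ to
$(G,\Omega_1)$. But the restriction of $\widehat\Omega$ to $\Sigma$ is the same for
both paths. We thus obtain a symplectomorphism from $(G,\Omega+d\zeta)$ to
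$(G,\Omega+d\zeta')$. It is the identity on $\del G$, and also outside the union of
the support of $\zeta$ and a thin collar.
\end{proof}

The third lemma puts the end of $V-W$ in the form required above. Its first part
adds uniform estimates to Giroux's construction of the Liouville compactification
by a real blowup \cite{Gi}.

\begin{lemma}[Normal Form at Infinity] \label{l:end}
Let $r_0>0$ be a sufficiently small constant. There are a closed manifold $K$ with
a $1$-form $\alpha$ and a closed $2$-form $\beta_K$, an identification of
$\{0<r\le r_0\}$ with $K\times(0,r_0]$ whose second component is $r$, and a
symplectic form $\omega'$ on $V-W$, such that:
\begin{itemize}
\item[(a)]
$\lambda=v\alpha$, where $v$ is a positive function which tends to $1$ as $r\to0$
and satisfies $-\del_r\log v\asymp r$;
\item[(b)]
$\omega'=\beta_K+d(v\alpha)$ for $r\le r_0/2$, and
$\alpha\wedge(\beta_K+d\alpha)^{n-1}$ is a volume form on $K$;
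\item[(c)]
there is a symplectomorphism $(V-W,\omega')\to(V-W,k\omega)$ which is the identity
on $\{r\ge r_0\}$;
\item[(d)]
where $r>r_0/8$, the form $\omega'-k\omega$ is negligible and the function
$(y,r)\mapsto v(y,r_0/4)$ is bounded.
\end{itemize}
\end{lemma}

\begin{proof}
Let $p\colon P\to V$ be the unit circle bundle of $L_1$, with connection form
$-2\pi i\,\widehat\alpha$ and metric $p^*g_k+\widehat\alpha^2$. Define
$\widehat s\colon P\to\C$ by $s_1(p(e))=\widehat s(e)\,e$. All derivatives of
$\widehat s$ and $\widehat\alpha$ are $O(1)$, and $\widehat s$ is
$\eta$-transverse. The set $F:=\widehat s^{\,-1}([0,\infty))$ is a domain with
boundary $K:=p^{-1}(W)$. The projection $p$ identifies $\Int F$ with $V-W$, and
under this identification $\widehat s$ and $\widehat\alpha$ restrict to $r$ and
$\lambda$. So $r$ and $\lambda$ extend smoothly to $F$. Let $\alpha$ be the form
induced by $\lambda$ on $K$.

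By $\eta$-transversality, the part of $F$ where $r\le\eta/2$ has uniformly bounded
geometry, and $|dr|\asymp1$ there. Since $TW$ is nearly complex, the volume form
$\alpha\wedge(d\alpha)^{n-1}=\alpha\wedge p^*\omega_1^{n-1}$ of $K$ has norm
$\asymp1$. Hence $dr\wedge\lambda\wedge(d\lambda)^{n-1}$ has norm $\asymp1$ along
$K$, and therefore on $\{r\le r_0\}\subset F$ if the constant $r_0\le\tau_0$ is
small. On this set, let $\nu$ be the vector field in the kernel of
$\lambda\wedge(d\lambda)^{n-1}$ with $dr(\nu)=1$. All its derivatives are $O(1)$.
Its flow identifies $\{r\le r_0\}\subset F$ with $K\times[0,r_0]$, with uniform
bounds on all derivatives in both directions.

For $r>0$ we have $\nu=Z/(Z\cdot r)$. Hence $\lambda(\nu)=0$ and the flow of $\nu$
preserves $\ker\lambda$, and by continuity this holds up to $r=0$. So
$\lambda=v\alpha$ with $v=1$ on $K$. Moreover $Z\cdot v=v$, and Lemma
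\ref{l:pot}(b) gives $-Z\cdot r=2\pi r\,Z\cdot\phi\asymp r^{-1}$. This proves (a).

Next, the pullback of $g_k$ to $K\times[0,r_0]$ is uniformly equivalent to
\begin{equation} \label{e:metric}
   dr^2+r^2\alpha^2+p^*(g_k|_W).
\end{equation}
Indeed, the map $K\times[0,r_0]\to V$ has bounded first and second derivatives and
collapses the circle fibers at $r=0$, which gives the upper bound. The lower bound
follows because, by (a), the volume form
$(d\lambda)^n=n\,v^{n-1}\del_rv\;dr\wedge\alpha\wedge(d\alpha)^{n-1}$ is comparable
to that of \eqref{e:metric}. Consequently the maps $\pi_t(y,r):=(y,tr)$,
$t\in[0,1]$, are uniformly Lipschitz for $g_k$.

Now consider the negligible closed form $\beta:=k\omega-\omega_1$. On the collar,
$$ \beta=\beta_K+d\gamma, \qquad\text{where}\quad \beta_K:=\pi_0^*\beta, \quad
   \gamma:=r\int_0^1\pi_t^*(\nu\hook\beta)\,dt. $$
The Lipschitz bound gives $|\gamma|=O(k^{-1/2}r)$ and $|d\gamma|=O(k^{-1/2})$ for
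$g_k$. Let $\chi$ be a fixed cutoff function of $r$, equal to $1$ for $r\le r_0/2$
and to $0$ for $r\ge3r_0/4$, and set
$$ \omega':=k\omega-d(\chi\gamma). $$
Then (b) holds, since $\beta_K+d\alpha=p^*(k\omega|_W)$. The forms
$k\omega-t\,d(\chi\gamma)$, $t\in[0,1]$, are uniformly non-degenerate on $V-W$, and
their Moser vector field has norm $O(r)$. As $|dr|=O(1)$, its orbits cannot reach
$W$ in finite time. This proves (c). Finally, (d) follows from the bounds on the
collar, because the inverse $s_1/|s_1|$ of $p\colon\Int F\to V-W$ is bounded on
$\{r>r_0/8\}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:model}]
By Lemma \ref{l:end}(c), we may replace $k\omega$ with $\omega'$. By (a), we can
use $v$ instead of $r$ as a coordinate on the end of $V-W$. Adding the boundary
$\{v=1\}$ makes $V-W$ the interior of a domain $G'$, and by (b) the form $\omega'$
extends to a symplectic form on $G'$. The boundary of $G\subset G'$ is the graph of
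the function $w(y):=v(y,r_0/4)$.

By (a) and (d), the function $a:=(1-w)/w$ is bounded on $\{r_0/8<r<r_0\}$ and
satisfies $a\asymp1$. Let $b$ and $\mu$ be given by Lemma \ref{l:bend}, with $\mu$
so small that $\{|\phi-c|\le\mu\}$ lies in $\{r_0/8<r<r_0/2\}$ and $b$ vanishes on
$\{\phi\le c-\mu\}$. Let $\chi$ be a fixed cutoff function of $\phi$, supported in
$\{|\phi-c|<\mu\}$ and equal to $1$ on $\del G$. On $\{\phi<c+\mu\}$, set
$$ \zeta:=d^{J_0}b+\chi a\,(\lambda-d^{J_0}\phi), \qquad
   \Omega:=\omega'+d\zeta. $$
By Lemmas \ref{l:pot}(a) and \ref{l:end}(d), the form $\omega'+t\,d\zeta$ differs
negligibly from
$$ (1-t)\,dd^{J_0}\phi+t\,dd^{J_0}(\phi+b). $$
So, for all $t\in[0,1]$, it is bounded and uniformly positive, with negligible
$(0,2)$-part. Along $\del G$ we have exactly $\zeta=a\lambda=(1-w)\,\alpha$. Lemma
\ref{l:collar}, with $w'=1$, now gives a symplectomorphism
$(G,\Omega)\to(G',\omega')$ which is the identity on $\{r\ge r_0\}$.
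\end{proof}

\section{Normal crossing divisors and global potentials} \label{s:pot}

We now prove Theorem \ref{t:pot}, and $N$ is the rank of the period group. As in
\cite{Op}, the first step is to write $[\omega]$ as a positive combination of
integral classes.

\begin{lemma}[Choice of the Classes] \label{l:classes}
There are integral classes $A_1,\dots,A_N$ at distance $O(1)$ from $k[\omega]$ and
weights $a_j\ge1/(4N)$ such that $\sum a_j=1+O(1/k)$ and $\sum a_jA_j=k[\omega]$.
If $k[\omega]$ is integral, then $A_1=k[\omega]$.
\end{lemma}

\begin{proof}
A basis $y_1,\dots,y_N$ of the period group gives $[\omega]=\sum y_le_l$, where the
$e_l$ are linearly independent integral classes. Let $E$ be their real span. Choose
$u_1,\dots,u_N\in E$ which have sum zero and span a complement of $\R[\omega]$. Let
$A_j$ be a point of the lattice $\bigoplus\Z e_l$ nearest to $k[\omega]+Mu_j$. In
$E/\R[\omega]$, the point $A_j/M$ is within $O(1/M)$ of $u_j$. So, if the constant
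$M$ is large, the origin is a barycenter of these points with coefficients at least
$1/(2N)$. The corresponding barycenter of the $A_j$ in $E$ is $(k+O(1))[\omega]$,
and it remains to rescale the coefficients. If $k[\omega]$ is integral, then $N=1$,
$u_1=0$, and $k[\omega]$ lies in the lattice.
\end{proof}

Near the crossings we have no smooth compactification of $V-W$. Exactness makes up
for this, by allowing us to absorb the end in infinitely many steps. The next lemma
involves no estimates.

\begin{lemma}[Extension over Liouville Ends] \label{l:liou}
Let $(X,d\lambda)$ be an exact symplectic manifold with Liouville field $Z$, and
let $\phi\colon X\to\R$ be a proper function, bounded below, with $Z\cdot\phi>0$ on
$\{\phi\ge c\}$. Suppose that $G_0:=\{\phi\le c\}$ carries a complex structure $J'$
for which $\phi$ is $J'$-convex and $\lambda=d^{J'}\phi$. Then $X$ carries a
complex structure $J$ and an exhausting $J$-convex function $\psi$ such that
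$d\lambda=dd^J\psi$. Moreover, $\psi$ has the same critical points as $\phi$, and
$(J,\psi)=(J',\phi)$ on any prescribed compact subset of $\Int G_0$.
\end{lemma}

\begin{proof}
Let $\alpha$ be the form induced by $\lambda$ on $K:=\del G_0$. The flow of $Z$
identifies a neighborhood of $\{\phi\ge c\}$ with a region of $K\times\R_{>0}$ in
which $\lambda=v\alpha$. The domains $G_j:=\{\phi\le c+j\}$ are bounded by the
graphs of functions $1=w_0<w_1<\cdots$.

Starting from $(J',\phi)$, we construct on each $G_j$ a complex structure $J'_j$
and a $J'_j$-convex function $\psi_j$ such that:
\begin{itemize}
\item
$dd^{J'_j}\psi_j=d\lambda$;
\item
$\del G_j$ is the maximal level set of $\psi_j$, it is regular, and
$d^{J'_j}\psi_j$ induces $w_j\alpha$ on it.
\end{itemize}
Given $(J'_j,\psi_j)$, choose $e_j<\max\psi_j$ so that the interior of
$E_j:=\{\psi_j\le e_j\}$ contains the critical points of $\psi_j$ and the domain
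$G_{j-1}$ (for $j=0$, the prescribed compact set). Apply Lemma \ref{l:bend} with
$a=w_{j+1}/w_j-1$ to get a function $b$ supported away from $E_j$. The form
$\zeta:=d^{J'_j}b$ induces $(w_{j+1}-w_j)\,\alpha$ on $\del G_j$, and all forms
$d\lambda+t\,d\zeta$, $t\in[0,1]$, are Kähler. Lemma \ref{l:collar} gives a
symplectomorphism
$$ \bigl(G_j,\,dd^{J'_j}(\psi_j+b)\bigr)\longrightarrow(G_{j+1},d\lambda) $$
which is the identity near $E_j$ and induces the identity of $K$ between the
boundaries. Let $(J'_{j+1},\psi_{j+1})$ be the image of $(J'_j,\psi_j+b)$. This
pair has the two required properties.

The new pair agrees with the old one on $E_j$. Outside $E_j$, the function
$\psi_{j+1}$ is greater than $e_j$ and has no critical points. So the sequence
stabilizes on compact sets to a pair $(J,\psi)$ on $X$, and $\{\psi\le e_j\}=E_j$
for all $j$. These compact sets cover $X$, so $\psi$ is exhausting.
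\end{proof}

\begin{proof}[Proof of Theorem \ref{t:pot}]
Apply Section \ref{s:don} to the classes and weights of Lemma \ref{l:classes}. The
forms $\sum a_j\omega_j$ and $k\omega$ are cohomologous and lie in $\cH$, so
$d\lambda=k\omega$ on $V-W$. By Lemma \ref{l:pot}, we can choose a constant $c$ so
large that $\{\phi\ge c-2\}$ lies in $\{r\le\tau_0\}$ and has volume at most
$\eps$. Proposition \ref{p:app}, applied to $\phi$ and $k\omega$ on $\{\phi<c+3\}$,
gives a complex structure $J'$ on $\{\phi<c+2\}$ with $J'-J_0$ negligible.

After adding to $\phi$ a negligible function supported in $\{\phi<c-2\}$, we may
assume that it is a Morse function. It is $J'$-convex on $\{\phi<c+2\}$. Let $\chi$
be a fixed cutoff function of $\phi$, equal to $1$ for $\phi\le c$ and to $0$ for
$\phi\ge c+1$, and set
$$ \lambda':=\chi\,d^{J'}\phi+(1-\chi)\,\lambda. $$
The difference $\lambda'-\lambda$ is negligible and compactly supported. So Moser's
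argument gives a diffeomorphism $h$ of $V-W$, differing negligibly from the
identity, with $h^*d\lambda'=k\omega$. By Lemma \ref{l:pot}(b), the function $\phi$
has positive derivative along the Liouville field of $\lambda'$ on $\{\phi\ge c\}$.
Lemma \ref{l:liou} then provides a pair $(J,\psi)$ with $d\lambda'=dd^J\psi$ which
coincides with $(J',\phi)$ on $\{\phi\le c-1\}$. The complex structure $h^*J$ and
the function $\frac1k\,\psi\circ h$ are as required, and \eqref{e:close} holds on
$\{\phi<c-2\}$.

Let us check that each $W_j$ is connected. Section \ref{s:stein} applies to the
section $s_j$ alone, so $V-W_j$ is Stein and has no homology above degree $n$.
Since $n\ge2$, duality gives $H^0(V,W_j)=H^1(V,W_j)=0$. Thus $W_j$ is non-empty and
connected.

Finally, suppose that $\omega$ is exact on the complement of a normal crossing
divisor $W'$ with $N'$ components. Then $[\omega]$ comes from
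$$ H^2(V,V-W';\R)\cong H_{2n-2}(W';\R), $$
which is spanned by the fundamental classes of the components. So $[\omega]$ is a
real combination of $N'$ integral classes. Its periods lie in the group generated
by the $N'$ coefficients, and therefore $N\le N'$.
\end{proof}

\end{document}
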